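\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\Hac}{\mathcal{H}_{\mathrm{ac}}}
\newcommand{\sess}{\sigma_{\mathrm{ess}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[Dispersion without Decay of the Potential]{Dispersion for One-Dimensional Schr\"odinger and Klein--Gordon Equations without Decay of the Potential}
\author{Claude}
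\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for one-dimensional Schr\"odinger operators absolutely continuous spectrum by itself forces dispersion.
For every uniformly locally integrable potential, each finite energy state in the absolutely continuous subspace tends to zero in $L^\infty$, and it spreads ballistically according to an explicit law.
If the two half-line spectral densities are positive and H\"older continuous of order $\alpha$ on an interval, then on this interval the $L^1\to L^\infty$ estimate holds with the rate $t^{-\min(\alpha,1/3)}$. The rate is $t^{-\min(\alpha,1/2)}$ if the potential has limits at $\pm\infty$. These exponents are optimal. We obtain the same decay for the Klein--Gordon equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long-time behavior of solutions of the Schr\"odinger equation
\begin{equation}\label{Schr}
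\I\dot u(x,t)=Hu(x,t),\quad H:=-\frac{d^2}{dx^2}+V(x),\quad (x,t)\in\R^2,
\end{equation}
and of the Klein--Gordon equation
\begin{equation}\label{KG}
\ddot u(x,t)=-(H+\kappa^2)u(x,t),\quad (x,t)\in\R^2,\quad \kappa>0.
\end{equation}
The potential is real, and our only standing assumption is
\begin{equation}\label{V}
\sup_{x\in\R}\int_x^{x+1}|V(y)|\,dy<\infty .
\end{equation}
Then $H$ is self-adjoint and bounded from below, with form domain $H^1(\R)$.

Egorova, Kopylova, Marchenko and Teschl \cite{EKMT} proved the estimate
\begin{equation}\label{EKMT}
\|\E^{-\I tH}P_c\|_{L^1\to L^\infty}=\mathcal O(t^{-1/2}),\quad t\to\infty,
\end{equation}
for all potentials with $(1+|x|)V\in L^1$, where $P_c$ projects onto the continuous subspace. They derived it from a regularity property of the scattering matrix. Our goal is to find out how much dispersion is left when the potential has no prescribed behavior at infinity, so that Jost solutions and a scattering matrix are not available. It turns out that every absolutely continuous state disperses, and that regularity of the Weyl functions at a single point gives a rate which is uniform on the whole line.

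To state the results we need some notation. For $z\in\C_+$ let $\psi_\pm(x,z)$, $x\ge0$, be the solution of $-\psi''+V(\pm x)\psi=z\psi$ which lies in $L^2(0,\infty)$ and equals $1$ at $x=0$. The Weyl functions are
\[
m_\pm(x,z)=\psi_\pm'(x,z)/\psi_\pm(x,z).
\]
Let $H_\pm$ be the Dirichlet operator on $(0,\infty)$ with potential $V(\pm x)$, and let $\rho_\pm$ be its spectral measure, that is, the measure in the Herglotz representation of $m_\pm(0,\cdot)$. Denote by $\Sigma_\pm$ the set of $E\in\R$ at which $m_\pm(0,\cdot)$ has a nontangential limit in $\C_+$. The absolutely continuous part of $\rho_\pm$ is $\pi^{-1}\im m_\pm(0,E)\,dE$ on $\Sigma_\pm$ (see \cite[Chapter~9]{Te}). For $E\in\Sigma_\pm$ the limit $m_\pm(x,E)\in\C_+$ exists for all $x\ge 0$, and we define the \emph{travel time}
\begin{equation}\label{tau}
\tau_\pm(x,E)=\int_0^x\frac{dy}{2\im m_\pm(y,E)} .
\end{equation}
For $V=0$ it equals $x/(2\sqrt E)$. Finally, $\Hac$ is the absolutely continuous subspace of $H$, and $\mu_f$ is the spectral measure of $H$ associated with $f$.

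For the Schr\"odinger equation we have three results.

\begin{theorem}\label{T1}
Assume \eqref{V} and let $f\in\Hac$. Then
\begin{equation}\label{spread}
\lim_{\eps\downarrow0}\ \limsup_{|t|\to\infty}\ \sup_{y\in\R}\int_y^{y+\eps|t|}|\E^{-\I tH}f(x)|^2dx=0 .
\end{equation}
If in addition $f\in H^1(\R)$, then
\begin{equation}\label{Lp}
\lim_{|t|\to\infty}\|\E^{-\I tH}f\|_{L^p}=0,\qquad 2<p\le\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Assume \eqref{V} and let $f\in\Hac$. There are positive measures $\mu_\pm$, carried by $\Sigma_\pm$, such that $\mu_++\mu_-=\mu_f$ and
\begin{equation}\label{law}
\lim_{t\to+\infty}\ \sup_{x\ge0}\Big|\int_{\pm y>x}|\E^{-\I tH}f(y)|^2dy-\mu_\pm\{E:\tau_\pm(x,E)\le t\}\Big|=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
Assume \eqref{V} and let $0<\alpha<1$. Suppose that on an open interval $I$ the measures $\rho_\pm$ are absolutely continuous, with strictly positive densities of class $C^\alpha_{\mathrm{loc}}(I)$. Then for every $\chi\in C_c^\infty(I)$
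\begin{equation}\label{disp}
\|\E^{-\I tH}\chi(H)\|_{L^1\to L^\infty}\le C(1+|t|)^{-\beta},\qquad t\in\R,
\end{equation}
with $\beta=\min(\alpha,1/3)$. If moreover there are constants $c_\pm$ with
\begin{equation}\label{limits}
\lim_{x\to\pm\infty}\int_x^{x+1}|V(y)-c_\pm|\,dy=0,
\end{equation}
then \eqref{disp} holds with $\beta=\min(\alpha,1/2)$.
\end{theorem}

For a general operator, absolute continuity gives local decay and a ballistic lower bound for time-averaged moments of the position \cite{La}. Neither fact prevents a wave packet from traveling without changing its shape, as it does for the operator $-\I\,d/dx$. Theorem~\ref{T1} says that no potential can produce this behavior, not even for a part of the packet along a sequence of times.

The earlier results on dispersion that we know of use a description of the generalized eigenfunctions for a particular class of potentials. For short-range potentials \eqref{EKMT} goes back to Weder \cite{We} and to Goldberg and Schlag \cite{GS}, and \cite{EKMT} removed the additional decay needed in the resonant case. Negative Coulomb-like potentials were treated recently by Hoshiya and Taira \cite{HT}. For $V\in L^p$, $p<2$, the evolution on $\Hac$ is described by the modified wave operators of Christ and Kiselev \cite{CK}; see also \cite{DM}. For periodic potentials the rate $t^{-1/3}$ appears in the work of Firsova \cite{Fi}, Korotyaev \cite{Kor} and Cuccagna \cite{Cu}. On the lattice we refer to Damanik, Fillman and Young \cite{DFY} for periodic potentials and to Bambusi and Zhao \cite{BZ} for small analytic quasi-periodic ones. Theorems~\ref{T1} and \ref{T2} require no such description. They apply to the absolutely continuous part of any almost periodic operator, without smallness or arithmetic conditions. They also apply to Avila's examples \cite{Av}, in which the generalized eigenfunctions are unbounded.

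Theorem~\ref{T2} has the following consequence.

\begin{corollary}\label{ergodic}
Let $V$ be a bounded stationary ergodic process with integrated density of states $\mathcal N$. Almost surely the following holds for all $f\in\Hac$. As $t\to+\infty$, the distribution of $x/t$ with respect to $|\E^{-\I tH}f(x)|^2dx$ converges weakly to the sum of the images of $\mu_\pm$ under the maps $E\mapsto\pm(\pi\mathcal N'(E))^{-1}$. The limit has no atoms.
\end{corollary}

Asymptotic velocities have been constructed, in a stronger sense, for periodic potentials \cite{AK} and for classes of quasi-periodic and limit-periodic operators \cite{GK,Yo}.

The hypothesis of Theorem~\ref{T3} concerns each half-line separately and involves no decay. For example, it holds whenever $H$ is reflectionless on $I$, since then the densities are positive and analytic. This covers periodic potentials, as well as Marchenko's nondecaying limits of multisoliton potentials \cite{Ma}. For potentials tending to zero, however slowly, the theorem gives the free rate $t^{-1/2}$ as soon as the densities are positive and of class $C^{1/2}$. By \cite[Theorem~1.2]{KT}, the bound \eqref{disp} implies the global Strichartz estimates
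\[
\|\E^{-\I tH}\chi(H)f\|_{L^q_tL^r_x}\le C\|f\|_{L^2},\qquad q,r\ge2,\quad \frac1q+\frac\beta r\le\frac\beta2 .
\]
Proposition~\ref{sharp} shows that the exponents in Theorem~\ref{T3} are optimal and that no rate can be added to \eqref{Lp}. Note that \eqref{disp} is local in energy. It says nothing about thresholds or about the limit $E\to\infty$, and therefore it does not contain \eqref{EKMT}.

We now turn to the Klein--Gordon equation, for which we assume
\begin{equation}\label{gap}
\inf\sess(H)>-\kappa^2 .
\end{equation}
Some condition of this kind is needed, because for $V=-\kappa^2$ equation \eqref{KG} is the free wave equation.

\begin{theorem}\label{T4}
Assume \eqref{V} and \eqref{gap}, and let $\om(E)=\sqrt{E+\kappa^2}$.

i) Theorems~\ref{T1}--\ref{T3} hold for $\E^{-\I t\om(H)}$ in place of $\E^{-\I tH}$, with the set in \eqref{law} replaced by $\{E:\tau_\pm(x,E)\le t\om'(E)\}$.

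ii) Every solution of \eqref{KG} with $u(0)\in H^1\cap\Hac$ and $\dot u(0)\in\Hac$ satisfies $\|u(t)\|_{L^p}\to0$ as $|t|\to\infty$ for $2<p\le\infty$.

iii) Under the assumptions of Theorem~\ref{T3}, and with the same $\beta$, solutions of \eqref{KG} satisfy
\[
\|\chi(H)u(t)\|_{L^\infty}\le C(1+|t|)^{-\beta}\big(\|u(0)\|_{L^1}+\|\dot u(0)\|_{L^1}\big).
\]
\end{theorem}

The proofs rest on two facts, which are established in Section~\ref{weyl-sec}. First, continuity of $m_\pm(0,\cdot)$ in the energy passes to $m_\pm(x,\cdot)$ uniformly in $x$, and it makes the Weyl solution behave locally in $E$ like $\E^{\I\tau E}$. Second, the phase of the Weyl solution is close to a Herglotz function which cannot be linear, because $H$ is bounded from below. We deduce from this that the travel time is never nearly constant on a set of energies of substantial measure, so different energies separate. In the H\"older continuous case we obtain, as in \cite{EKMT}, an oscillatory integral whose amplitude is controlled uniformly in the space variables. The use of a Herglotz representation to bound the third derivative of a phase from below is known from the periodic case \cite{Kor,DFY}.

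\section{Continuity properties of the Weyl functions}\label{weyl-sec}

We work on the right half-line and omit the index $+$. The left half-line is covered by replacing $V(x)$ with $V(-x)$. Constants may depend on $V$ and on compact sets of energies, but not on $x$, $y$ or $t$. Lebesgue measure is denoted by $|\cdot|$.

In order to treat both equations at once, we let $\om$ stand for either of the functions
\begin{equation}\label{omega}
\om(z)=z,\qquad \om(z)=\sqrt{z+\kappa^2}\quad\text{(principal branch)}.
\end{equation}
We fix a number $E_0<\inf\sess(H)$. In the second case we assume \eqref{gap} and take $E_0>-\kappa^2$.

Let $v$ solve $-v''+Vv=zv$. Its \emph{flux} $\im(\ol vv')$ satisfies
\begin{equation}\label{flux}
\frac{d}{dx}\im(\ol vv')=-\im z\,|v|^2 .
\end{equation}
On an interval of length one we have $\sup|v'|\le(2+\|V-z\|_{L^1})\sup|v|$ and $\sup|v|^2\le\|v\|_{L^2}^2+2\|v\|_{L^2}\|v'\|_{L^2}$. Hence, for $z$ in a bounded set,
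\begin{equation}\label{local}
|v(x)|^2+|v'(x)|^2\le C\int_x^{x+1}|v(y)|^2dy .
\end{equation}
The flux of the Weyl solution is $|\psi(x,z)|^2\im m(x,z)=\im z\int_x^\infty|\psi|^2dy$. Together with \eqref{local} this gives
\begin{equation}\label{compact}
\im m(x,z)\ge c\,\im z\,\big(1+|m(x,z)|^2\big)
\end{equation}
for bounded $z\in\C_+$. Thus, if $z$ stays in a compact subset of $\C_+$, then so does $m(x,z)$, uniformly in $x$.

For $E\in\Sigma$ let $\psi(\cdot,E)$ be the solution with initial data $(1,m(0,E))$. By \eqref{flux},
\begin{equation}\label{modulus}
|\psi(x,E)|^2\im m(x,E)=\im m(0,E).
\end{equation}
Put
\[
\varphi(x,E)=\frac{\psi(x,E)}{\sqrt{\im m(0,E)}},\qquad Y(x,E)=\big(\varphi(x,E),\varphi'(x,E)\big)\in\C^2,
\]
and $Y=0$ for $E\notin\Sigma$. Then $\varphi$ has flux one and $\tau(x,E)=\frac12\int_0^x|\varphi(y,E)|^2dy$. We call a compact set $K\subset\Sigma$ \emph{regular} if $Y(0,\cdot)$ is bounded on $K$. Countably many regular sets cover $\Sigma$ up to a null set, and $\om'$ is bounded above and below on each of them.

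We need one auxiliary solution. For $a\in\C_+$ let $v_a(x,z)$ be the solution with initial data $(1,\ol a)$. By \eqref{flux} its flux is negative for $x\ge0$ and $\im z\ge0$. Therefore
\[
n_a(x,z):=-v_a'(x,z)/v_a(x,z)
\]
is analytic in $z\in\C_+$, continuous up to $\R$, and takes values in $\C_+$.

Let $d(b,a)=|b-a|/|b-\ol a|\le1$ be the pseudohyperbolic distance, and let $dP_z(E)=\pi^{-1}\im z\,|E-z|^{-2}dE$ be the Poisson measure. Our first lemma is a quantitative variant of an argument of Breimesser and Pearson \cite{BP}, see also \cite{Re}. The monotonicity of the entropy in \cite{BD} is of a similar nature.

\begin{lemma}\label{L:prop}
For all $x\ge0$ and $z_0,a\in\C_+$,
\begin{equation}\label{prop}
\im z_0\,\frac{|\partial_zm(x,z_0)|}{\im m(x,z_0)}\le2\int_\R d\big(m(0,E),a\big)\,dP_{z_0}(E).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C(b)=(b-m(x,z_0))/(b-\ol{m(x,z_0)})$. The functions
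\[
f_+(z)=\mathcal C\big(m(x,z)\big),\qquad f_-(z)=\ol{\mathcal C\big(-\ol{n_a(x,z)}\big)}
\]
are analytic in $\C_+$ and bounded by one, and $f_+(z_0)=0$. For real $E$ the transfer matrix from $0$ to $x$ is real with determinant one. It acts on logarithmic derivatives of solutions as an automorphism of $\C_+$, and so it preserves $d$. It maps $m(0,E)$ to $m(x,E)$ and $a$ to $-\ol{n_a(x,E)}$. Hence, almost everywhere on $\R$,
\[
|f_+-\ol{f_-}|\le2\,\frac{|f_+-\ol{f_-}|}{|1-f_+f_-|}=2d\big(m(0,E),a\big).
\]
Let $b_0(z)=(z-z_0)/(z-\ol{z_0})$. The functions $f_+/b_0$ and $f_-b_0$ are bounded and analytic, and the second one vanishes at $z_0$. The Poisson formula gives
\[
\im z_0\,\frac{\partial_zm(x,z_0)}{\im m(x,z_0)}=\frac{f_+}{b_0}(z_0)=\int_\R f_+\ol{b_0}\,dP_{z_0}=\int_\R(f_+-\ol{f_-})\,\ol{b_0}\,dP_{z_0},
\]
and \eqref{prop} follows.
\end{proof}

The next bound is essentially due to Last and Simon \cite{LS}.

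\begin{lemma}\label{L:mean}
If $K$ is regular, then for $0\le y\le x$
\begin{equation}\label{mean}
\int_K|Y(x,E)|^2dE\le C,\qquad \int_K\big(\tau(x,E)-\tau(y,E)\big)dE\le C(x-y).
\end{equation}
\end{lemma}

\begin{proof}
Write $v=v_\I$ and $n=n_\I$. The function $\mathcal G(z)=-(m(x,z)+n(x,z))^{-1}$ is Herglotz, and $|\mathcal G(\I)|\le1/\im m(x,\I)\le C$. For $E\in\Sigma$ we have $|v|^2\im n=1$ by \eqref{flux}, and $(m+n)v\psi=m(0,E)+\I$ because the Wronskian is constant. Hence
\[
\im\mathcal G(E)\ge\frac{\im n}{|m+n|^2}=\frac{|\psi(x,E)|^2}{|m(0,E)+\I|^2}\ge\frac{|\varphi(x,E)|^2}{2|Y(0,E)|^2}.
\]
Since $\int\im\mathcal G\,dP_\I\le\im\mathcal G(\I)$, we get $\int_K|\varphi(x,E)|^2dE\le C$. Both bounds follow by integration in $x$, the first one with the help of \eqref{local}.
\end{proof}

Next we compare solutions at nearby energies. Fix $E\in\Sigma$ and $z\in\C$. Write a solution $v$ at energy $z$ as $(v,v')=p\,Y(x,E)+q\,\ol{Y(x,E)}$, and call $(p,q)$ its \emph{coordinates}. The flux of $v$ is $|p|^2-|q|^2$, and variation of constants gives
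\begin{equation}\label{system}
\frac{d}{dx}\begin{pmatrix}p\\q\end{pmatrix}=\frac{\I(z-E)}2\begin{pmatrix}|\varphi|^2&\ol\varphi^{\,2}\\-\varphi^2&-|\varphi|^2\end{pmatrix}\begin{pmatrix}p\\q\end{pmatrix}.
\end{equation}
Let $U(x,E,z)$ be the fundamental matrix of \eqref{system} which equals the identity at $x=0$. Then
\begin{equation}\label{Ubound}
\det U=1,\qquad \|U(x,E,z)\|\le\E^{2|z-E|\tau(x,E)} .
\end{equation}
The following lemma is a version of the bulk universality theorem of Eichinger, Luki\'c and Simanek \cite{ELS}; for the ergodic case see \cite{ALS}. We give a short proof.

\begin{lemma}\label{L:univ}
Let $E\in\Sigma$, $x_n\ge0$ and $\lambda_n\to\infty$. If $\tau_n:=\tau(x_n,E)/\lambda_n$ is bounded, then
\begin{equation}\label{univ}
U(x_n,E,E+\zeta/\lambda_n)-\diag\big(\E^{\I\zeta\tau_n},\E^{-\I\zeta\tau_n}\big)\to0
\end{equation}
locally uniformly in $\zeta\in\C$.
\end{lemma}

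\begin{proof}
By \eqref{Ubound} and Montel's theorem we may assume that $\tau_n\to\tau_*$ and that the matrices $U$ converge locally uniformly. The limit is entire of exponential type and has determinant one. Let $(p(\zeta),q(\zeta))$ be its first column.

If $\im\zeta\le0$, the flux is nondecreasing, so $|p|^2-|q|^2\ge1$. If $\im\zeta>0$, consider the solution $\psi(\cdot,E+\zeta/\lambda_n)/\sqrt{\im m(0,E)}$. Its coordinates at $0$ tend to $(1,0)$, since $m(0,\cdot)$ has a nontangential limit at $E$. Its flux at $x_n$ is positive, and so $|p|\ge|q|$ in this case too. As $p$ and $q$ have no common zero, $p$ has no zeros and $q/p$ is a bounded entire function. It vanishes at $0$, whence $q\equiv0$.

Being of exponential type and without zeros, $p$ is the exponential of an affine function. By \eqref{system} we have $p(0)=1$ and $p'(0)=\I\tau_*$, so $p(\zeta)=\E^{\I\zeta\tau_*}$. Complex conjugation of solutions shows that the second column is $(\ol{q(\ol\zeta)},\ol{p(\ol\zeta)})$.
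\end{proof}

For $z\in\C_+\cup\Sigma$ set
\begin{equation}\label{F}
F(x,z)=\frac{\psi'(x,z)+\I\psi(x,z)}{m(0,z)+\I}=\frac{m(x,z)+\I}{m(0,z)+\I}\,\exp\int_0^xm(y,z)\,dy .
\end{equation}
Since $|v'+\I v|^2=|v|^2+|v'|^2+2\im(\ol vv')$ and the flux of $\psi$ is positive, $|\psi'+\I\psi|$ lies between $|(\psi,\psi')|$ and $\sqrt2\,|(\psi,\psi')|$. By \eqref{Ubound} the transfer matrix at energy $z$ and its inverse have norm at most $|Y(x,E)||Y(0,E)|\E^{2|z-E|\tau(x,E)}$. Consequently
\begin{equation}\label{Fbound}
\big|\log|F(x,z)|\big|\le\log\big(\sqrt2\,|Y(x,E)||Y(0,E)|\big)+2|z-E|\tau(x,E)
\end{equation}
for all $z\in\C_+$ and $E\in\Sigma$.

\begin{corollary}\label{C:meas}
Let $K$ be regular, $0\le x_n\le\lambda_n\to\infty$, and $\tau_n(E)=\tau(x_n,E)/\lambda_n$. Then for every $\sigma\in\R$, in measure on $K$,
\begin{align}\label{shift}
&Y(x_n,E+\sigma/\lambda_n)-\E^{\I\sigma\tau_n(E)}Y(x_n,E)\to0,\\
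\label{deriv}
&(\I\lambda_n)^{-1}(\partial_z\log F)(x_n,E+\I/\lambda_n)-\tau_n(E)\to0 .
\end{align}
\end{corollary}

\begin{proof}
By Lemma~\ref{L:mean} the set $K_{n,N}=\{E\in K:\tau_n(E)\le N,\ |Y(x_n,E)|^2\le N\}$ satisfies $|K\setminus K_{n,N}|\le C/N$. It is therefore enough to prove both claims after multiplication by the indicator function of $K_{n,N}$, with $N$ fixed. After this multiplication \eqref{univ} holds at every $E\in K$, and hence in measure.

Translations are continuous in measure, so $Y(0,E+\sigma/\lambda_n)\to Y(0,E)$ in measure on $K$. Thus the coordinates of $\varphi(\cdot,E+\sigma/\lambda_n)$ at $0$ tend to $(1,0)$ in measure. By \eqref{univ} its coordinates at $x_n$ are $(\E^{\I\sigma\tau_n},0)+o(1)$ in measure, which is \eqref{shift}.

For \eqref{deriv} fix $E$. The coordinates of $\psi(\cdot,E+\zeta/\lambda_n)/\sqrt{\im m(0,E)}$ at $x_n$ are $(\E^{\I\zeta\tau_n},0)+o(1)$, locally uniformly in $\zeta\in\C_+$. Since $|\ol\varphi'+\I\ol\varphi|\le|\varphi'+\I\varphi|$, it follows that
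\[
F(x_n,E+\zeta/\lambda_n)/F(x_n,E)-\E^{\I\zeta\tau_n}\to0
\]
locally uniformly in $\C_+$. Now take the logarithmic derivative at $\zeta=\I$.
\end{proof}

Finally we consider spatial averages of the Weyl function. This is where the semiboundedness of $H$ enters.

\begin{lemma}\label{L:avg}
Let $0\le y_n\le x_n$ and $x_n-y_n\to\infty$. A subsequence of
\[
\frac1{x_n-y_n}\int_{y_n}^{x_n}m(s,z)\,ds
\]
converges locally uniformly in $\C_+$. Every such limit $M$ has the following properties.

a) There is no $b\in\R$ with $M'\equiv\I b\,\om'$.

b) If $-\I M$ continues analytically, with real values, across an open interval $I_1\subset(E_0,\infty)$, then $W=-\I M\circ\om^{-1}$ satisfies $W'''>0$ on $\om(I_1)$.
\end{lemma}

\begin{proof}
By \eqref{compact} limits exist and satisfy $\im M>0$ in $\C_+$. Since $E_0<\inf\sess(H)$, there is $s_0$ such that for $s\ge s_0$ the Dirichlet operator on $(s,\infty)$ has its spectrum in $[E_0,\infty)$. By the Herglotz representation and \eqref{compact}, the functions $m(s,\cdot)$, $s\ge s_0$, are analytic and locally uniformly bounded in $\C\setminus[E_0,\infty)$, and they are real on $(-\infty,E_0)$. The values $s<s_0$ do not affect the limit. Hence $M$ extends analytically to $\C\setminus[E_0,\infty)$ and is real on $(-\infty,E_0)$.

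On an interval just below $E_0$ both $M$ and $\om$ are real and $\om'>0$. So $M'\equiv\I b\,\om'$ would force $b=0$, and $M$ would be a real constant. This contradicts $\im M>0$ and proves a).

For $z\in\C_+$ the flux of $\psi$ decreases, and therefore
\[
2\re\int_y^xm(s,z)\,ds=\log\frac{|\psi(x,z)|^2}{|\psi(y,z)|^2}\le\log\frac{\im m(y,z)}{\im m(x,z)}\le C .
\]
Thus $\re M\le0$ in $\C_+$, and by symmetry and continuity in $\C\setminus[E_0,\infty)$. The function $\om^{-1}(\zeta)$, which is $\zeta$ or $\zeta^2-\kappa^2$, maps $\C_+$ into $\C\setminus[E_0,\infty)$. Hence $W$ is analytic in $\C_+$ with $\im W\ge0$. In the situation of b), the measure $\gamma$ in its Herglotz representation vanishes on $\om(I_1)$, and
\[
W'''(\xi)=6\int_\R\frac{d\gamma(s)}{(s-\xi)^4},\qquad\xi\in\om(I_1).
\]
If $\gamma$ were zero, $W$ would be a real affine function, contrary to a).
\end{proof}

\section{The Schr\"odinger equation}\label{S-sec}

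In this section we prove Theorems~\ref{T1} and \ref{T2}. The Schr\"odinger equation corresponds to $\om(E)=E$. We keep the letter $\om$, since all arguments of this section and the proof of Theorem~\ref{T3} are valid for both functions in \eqref{omega}.

The main step is to show that only few energies arrive at a given place at a given time. The proof is a quantitative form of the Lusin--Privalov uniqueness argument. We use Lavrentiev's theorem: in the domain above the graph of a function with Lipschitz constant one, harmonic measure and arc length are $A_\infty$-equivalent, with absolute constants (see \cite[Section~VII.4]{GM} or \cite{Da}).

\begin{lemma}\label{L:anti}
Let $K$ be regular. If $x_n,t_n\ge0$, $\lambda_n:=x_n+t_n\to\infty$ and $\eps_n\to0$, then the measure of
\[
A_n=\{E\in K:|\tau(x_n,E)-t_n\om'(E)|\le\eps_n\lambda_n\}
\]
tends to zero.
\end{lemma}

\begin{proof}
Suppose not. Passing to a subsequence, we may assume $|A_n|\ge2\delta>0$ and $t_n/x_n\to b\in[0,\infty]$. If $b=\infty$, then $\tau(x_n,\cdot)/\lambda_n\to0$ in $L^1(K)$ by \eqref{mean}, whereas $t_n\om'/\lambda_n\to\om'\ge c>0$. This is impossible. So $b<\infty$ and $x_n\to\infty$, and $\tau(x_n,\cdot)/x_n-b\om'\to0$ uniformly on $A_n$. Consider the analytic functions
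\[
G_n(z)=\frac1{\I x_n}\,\partial_z\log F(x_n,z)-b\,\om'(z),\qquad z\in\C_+ .
\]
By \eqref{mean} and by \eqref{deriv}, applied with $x_n$ in place of $\lambda_n$, there are a constant $N$ and compact sets $B_n\subset A_n$ such that for large $n$
\begin{equation}\label{Bn}
|B_n|\ge\delta,\qquad |Y(x_n,E)|\le N\ \text{ and }\ \tau(x_n,E)\le Nx_n\ \text{ on }B_n,
\end{equation}
and
\[
\eta_n:=\sup_{E\in B_n}|G_n(E+\I/x_n)|\to0 .
\]

Introduce the domains
\[
D_n=\{z:\im z>\dist(\re z,B_n)+1/x_n\}.
\]
We claim that $|G_n|\le C$ in $D_n$, with $C$ independent of $n$. Let $z\in D_n$ and let $E\in B_n$ be closest to $\re z$. If $|z'-z|\le\frac12\im z$, then $|z'-E|\le3\im z$. From \eqref{Fbound}, \eqref{Bn} and $x_n\im z\ge1$ we get
\[
\big|\log|F(x_n,z')|\big|\le Cx_n\im z .
\]
The gradient estimate for harmonic functions gives $|\partial_z\log F(x_n,z)|\le Cx_n$. Also $\om'$ is bounded on $D_n$ uniformly in $n$, because in the second case of \eqref{omega} the domains stay away from $-\kappa^2$. This proves the claim.

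Let $K\subset[-R,R]$, and let $\Delta$ be the disc of radius one centered at $\I(2R+4)$. For large $n$ it lies in $D_n$, at a distance from $\partial D_n$ which is bounded above and below. The set $B_n+\I/x_n$ is contained in the part of $\partial D_n$ over $[-R,R]$ and has length at least $\delta$. By Lavrentiev's theorem its harmonic measure in $D_n$, seen from any point of $\Delta$, is at least some $c=c(\delta,R)>0$. The two-constants theorem yields $|G_n|\le C\eta_n^{\,c}\to0$ on $\Delta$.

On the other hand, by \eqref{F}, \eqref{compact} and Lemma~\ref{L:avg}, a subsequence of $G_n$ converges in $\C_+$ to $-\I M'-b\om'$, with $M$ as in that lemma. Hence $M'\equiv\I b\om'$, which contradicts Lemma~\ref{L:avg}~a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
{\it Step i) Reduction to a half-line.}
A Dirichlet condition at $0$ turns $H$ into $H_-\oplus H_+$ and changes the resolvent by an operator of rank one. We use the Kato--Birman theorem and the invariance principle \cite[Theorems~XI.9 and XI.11]{RS}. (In the second case of \eqref{omega} we continue $\om$ from $[E_0,\infty)$ to a smooth function on $\R$ with positive derivative.) They provide $f_\pm$ in the absolutely continuous subspaces of $H_\pm$ such that
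\[
\big\|\E^{-\I t\om(H)}f-\E^{-\I t\om(H_-)}f_-\oplus\E^{-\I t\om(H_+)}f_+\big\|_{L^2}\to0,\qquad t\to+\infty .
\]
Let $\mu_\pm$ be the spectral measures of $f_\pm$. The intertwining property gives $\mu_++\mu_-=\mu_f$.

The eigenfunction expansion of $H_+$ shows that for some $g\in L^2(\Sigma)$
\begin{equation}\label{expansion}
\E^{-\I t\om(H_+)}f_+(x)=u_g(x,t):=\frac1{\sqrt\pi}\int_\Sigma\E^{-\I t\om(E)}g(E)\im\varphi(x,E)\,dE .
\end{equation}
Here $d\mu_+=|g|^2dE$, and $g\mapsto u_g(\cdot,t)$ is an isometry. It suffices to prove that, for arbitrary sequences $t_n\to\infty$ and $x_n\ge0$,
\begin{equation}\label{goal}
\int_0^{x_n}|u_g(y,t_n)|^2dy-\int_{\tau(x_n,E)>t_n\om'(E)}|g(E)|^2dE\to0 .
\end{equation}
Both terms are quadratic forms in $g$ of norm at most one. So we may assume that $g$ is bounded and supported in a regular set $K$. Let $\varsigma\in C_c[0,\infty)$ satisfy $0\le\varsigma\le1$ and $\varsigma=1$ on $[0,N]$, and put
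\[
g_n(E)=g(E)\,\varsigma(|Y(x_n,E)|).
\]
By \eqref{mean} we have $\|g-g_n\|_{L^2}\le C/N$. It is therefore enough to prove \eqref{goal} with $g_n$ in place of $g$, for each fixed $N$.

{\it Step ii) A formula for the mass.}
Define the $\C^2$-valued functions
\[
h_n^+=\E^{-\I t_n\om}g_nY(x_n,\cdot),\qquad h_n^-=\E^{-\I t_n\om}g_n\ol{Y(x_n,\cdot)} .
\]
They are uniformly bounded and supported in $K$. Let $w(\cdot,s)=\E^{-\I sH_+}u_{g_n}(\cdot,t_n)$. By \eqref{expansion},
\[
(w,w')(x_n,s)=\frac1{\I\sqrt2}\,\mathcal F(h_n^+-h_n^-)(s),\qquad \mathcal Fh(s)=\frac1{\sqrt{2\pi}}\int_\R\E^{-\I sE}h(E)\,dE .
\]
We have $\frac d{ds}\int_0^{x_n}|w|^2dy=-2\im(\ol ww')(x_n,s)$, and $\int_0^{x_n}|w|^2dy\to0$ as $s\to\infty$ by the Riemann--Lebesgue lemma. Let $D=-\I\,d/dE$ and let $\Pi$ be the spectral projection of $D$ for $(0,\infty)$. Integrating over $s>0$ and using Plancherel's theorem, we obtain
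\begin{equation}\label{mass}
\int_0^{x_n}|u_{g_n}(y,t_n)|^2dy=\im\int_\R\ol{k_1}\,k_2\,dE,\qquad (k_1,k_2)=\Pi(h_n^+-h_n^-).
\end{equation}

{\it Step iii) The action of $\Pi$.}
Let $\lambda_n=x_n+t_n$ and
\[
\nu_n^\pm(E)=\frac{\pm\tau(x_n,E)-t_n\om'(E)}{\lambda_n},\qquad E\in K .
\]
We claim that for each $\sigma\in\R$
\begin{equation}\label{transl}
\big\|h_n^\pm(\cdot+\sigma/\lambda_n)-\E^{\I\sigma\nu_n^\pm}h_n^\pm\big\|_{L^2}\to0 .
\end{equation}
Indeed, $g(\cdot+\sigma/\lambda_n)\to g$ in $L^2(\R)$, and
\[
t_n\big(\om(E+\sigma/\lambda_n)-\om(E)\big)-\sigma t_n\om'(E)/\lambda_n\to0
\]
uniformly on $K$. The map $Y\mapsto\varsigma(|Y|)Y$ is bounded, uniformly continuous, and commutes with multiplication by unimodular numbers. So \eqref{transl} follows from \eqref{shift} and bounded convergence.

Translation by $\sigma/\lambda_n$ is the operator $\E^{\I\sigma D/\lambda_n}$. Integrating \eqref{transl} against the Fourier transform of a function $Q\in C_c^\infty(\R)$, we get
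\begin{equation}\label{calculus}
\big\|Q(D/\lambda_n)h_n^\pm-Q(\nu_n^\pm)h_n^\pm\big\|_{L^2}\to0 .
\end{equation}
The functions $\nu_n^\pm$ are bounded in $L^1(K)$ by \eqref{mean}, and $|\nu_n^-|\ge|\nu_n^+|$. Hence Lemma~\ref{L:anti} implies
\begin{equation}\label{tight}
\lim_{\eps\downarrow0}\limsup_{n\to\infty}\big|\{E\in K:|\nu_n^\pm(E)|\notin[\eps,1/\eps]\}\big|=0 .
\end{equation}
Choose $Q_1\in C_c^\infty(0,\infty)$ with $0\le Q_1\le1$ and $Q_1=1$ on $[\eps,1/\eps]$, and let $Q_2(s)=Q_1(-s)$. Write $\approx$ for equality up to an error whose $L^2$ norm tends to zero when first $n\to\infty$ and then $\eps\to0$. By \eqref{calculus} and \eqref{tight},
\[
\Pi h_n^\pm\approx\Pi\,(Q_1+Q_2)(D/\lambda_n)h_n^\pm=Q_1(D/\lambda_n)h_n^\pm\approx Q_1(\nu_n^\pm)h_n^\pm\approx\mathbf 1_{\{\nu_n^\pm>0\}}h_n^\pm .
\]
The first and the last expression do not depend on $\eps$, and $\nu_n^-<0$. Therefore
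\[
\Pi(h_n^+-h_n^-)=\mathbf 1_{\{\nu_n^+>0\}}h_n^++o(1)\quad\text{in }L^2 .
\]
We insert this into \eqref{mass}. Since $\im(\ol\varphi\varphi')=1$, the right-hand side becomes $\int_{\nu_n^+>0}|g_n|^2dE+o(1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Complex conjugation reverses time, so let $t\to+\infty$. An interval containing the origin can be split into two, and we only need to consider intervals in $[0,\infty)$. By Theorem~\ref{T2}, \eqref{spread} will follow if we show that
\[
S_n=\{E\in\Sigma:\tau(y_n,E)\le t_n\om'(E)<\tau(y_n+\eps_nt_n,E)\}
\]
satisfies $\mu_+(S_n)\to0$ whenever $t_n\to\infty$, $\eps_n\downarrow0$ and $y_n\ge0$. As $\mu_+$ is finite and absolutely continuous, it is enough to check that $|S_n\cap K|\to0$ for regular $K$. By \eqref{mean},
\[
\tau(y_n+\eps_nt_n,E)-\tau(y_n,E)\le\sqrt{\eps_n}\,t_n
\]
for all $E\in K$ outside a set of measure $C\sqrt{\eps_n}$. At the points of $S_n$ where this holds we have $|\tau(y_n,E)-t_n\om'(E)|\le\sqrt{\eps_n}\,t_n$. The measure of the set of such points tends to zero by Lemma~\ref{L:anti}. This proves \eqref{spread}.

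If $f\in H^1$, then $u(t)=\E^{-\I t\om(H)}f$ is bounded in $H^1$, the form domain of $H$. The inequality
\[
\|u\|_{L^\infty}^2\le C\|u\|_{H^1}\sup_y\|u\|_{L^2(y,y+1)}
\]
and \eqref{spread} give \eqref{Lp} for $p=\infty$. Interpolation with the $L^2$ norm gives the other values of $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ergodic}]
For fixed $E$ the event $E\in\Sigma_\pm$ is invariant under translations, and on this event the process $y\mapsto m_\pm(y,E)$ is stationary. By Kotani's formula \cite{Kot}, the expectation of $(2\im m_\pm(0,E))^{-1}$ equals $\pi\mathcal N'(E)\in(0,\infty)$ for almost every $E$ at which the event has probability one. The ergodic theorem and Fubini's theorem show that, almost surely, $\tau_\pm(x,E)/x\to\pi\mathcal N'(E)$ for almost every $E\in\Sigma_\pm$. Now take $x=ct$, $c>0$, in \eqref{law}. The limit has no atoms by \eqref{spread}.
\end{proof}

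\section{The Schr\"odinger equation (H\"older continuous case)}\label{H-sec}

Here we prove Theorem~\ref{T3} and show that it is optimal. Under its assumptions the Plemelj--Privalov theorem shows that $m_\pm(0,\cdot)$ extend continuously to $I$. The boundary values are locally of class $C^\alpha$ and have positive imaginary parts. We first transfer these properties to all $x$.

\begin{lemma}\label{L:holder}
Let $I'\subset I$ be a compact interval. On the rectangle $I'+\I[0,1]$ the functions $m(x,\cdot)$, $x\ge0$, are uniformly bounded in $C^\alpha$ and satisfy $\im m(x,\cdot)\ge c>0$.
\end{lemma}

\begin{proof}
Let $z=E_1+\I\eta$ with $E_1\in I'$ and $0<\eta\le1$. Take $a=m(0,E_1)$ in Lemma~\ref{L:prop}. Then $d(m(0,E),a)\le C|E-E_1|^\alpha$ for almost all $E\in\R$. Since $\alpha<1$, we obtain
\[
|\partial_zm(x,z)|\le C\eta^{\alpha-1}\im m(x,z).
\]
In particular $|\partial_\eta\log\im m(x,z)|\le C\eta^{\alpha-1}$. Integrating from $\eta=1$, where \eqref{compact} applies, we find that $\im m(x,z)$ is bounded above and below. Hence $|\partial_zm(x,z)|\le C\eta^{\alpha-1}$. Integration of this bound along vertical and horizontal segments gives the H\"older estimate.
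\end{proof}

Fix a compact interval $J\subset I$ which contains $\supp\chi$. The next lemma takes the place of the factorization of a Jost solution into a plane wave and an amplitude.

\begin{lemma}\label{L:factor}
Let $0\le y\le x$ and $L=x-y$. Then
\[
\frac{\psi(x,E)}{\psi(y,E)}=a(E)\,\E^{\I\theta(\om(E))},\qquad E\in J,
\]
where $\|a\|_{C^\alpha(J)}\le C$, and $\theta$ is a smooth real function on $\om(J)$ with
\begin{equation}\label{theta3}
|\theta'|+|\theta''|\le C(1+L),\qquad\theta'''\ge cL-C .
\end{equation}
If \eqref{limits} holds, then also
\begin{equation}\label{theta2}
-\theta''\ge cL-C .
\end{equation}
The constants $c,C>0$ do not depend on $x$ and $y$.
\end{lemma}

\begin{proof}
The function $\Lambda(z)=\int_y^xm(s,z)\,ds$ is a logarithm of $\psi(x,z)/\psi(y,z)$. By \eqref{compact} and Lemma~\ref{L:holder} it is continuous on $\C_+\cup I$ and bounded by $CL$ on compact subsets. By \eqref{modulus},
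\[
\re\Lambda(E)=\frac12\log\frac{\im m(y,E)}{\im m(x,E)},\qquad E\in I,
\]
so $\re\Lambda$ is bounded in $C^\alpha_{\mathrm{loc}}(I)$ uniformly in $x$ and $y$. Choose a real function $\chi_1\in C_c^\infty(I)$ which equals one on an open interval $I_1\supset J$, and put
\[
B(z)=\frac1{\pi\I}\int_\R\frac{\chi_1(E)\re\Lambda(E)}{E-z}\,dE,\qquad\Theta=-\I(\Lambda-B).
\]
By the Plemelj--Privalov theorem, $B$ is uniformly bounded in $C^\alpha(\ol{\C_+})$ and $\re B=\chi_1\re\Lambda$ on $\R$. Thus $\Theta$ is real on $I_1$. It extends by reflection to $\Omega=\C_+\cup I_1\cup\C_-$ and is bounded by $C(1+L)$ on compact subsets of $\Omega$. We set $a=\E^B$ and $\theta=\Theta\circ\om^{-1}$. Cauchy's estimates bound the first three derivatives of $\theta$ on $\om(J)$ by $C(1+L)$.

It remains to prove the lower bounds for large $L$. Take any sequence of pairs $(y,x)$ with $L\to\infty$. Along a subsequence $\Theta/L$ converges locally uniformly in $\Omega$. Since $B$ is bounded, the limit equals $-\I M$ in $\C_+$, with $M$ as in Lemma~\ref{L:avg}. By part b) of that lemma, $\theta'''/L$ converges uniformly on $\om(J)$ to the positive function $W'''$. As the sequence was arbitrary, $\theta'''\ge cL$ for all large $L$. This gives \eqref{theta3}.

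If \eqref{limits} holds, then $m(s,z)\to\I\sqrt{z-c_+}$ as $s\to\infty$, since the Weyl function depends continuously on the potential in $L^1_{\mathrm{loc}}$. Moreover $I\subset(c_+,\infty)$. So $W(\xi)$ is $\sqrt{\xi-c_+}$ in the first case of \eqref{omega}. In the second case it is $\sqrt{\xi^2-\kappa^2-c_+}$, and $\kappa^2+c_+>0$ by \eqref{gap}. In both cases $W''<0$ on $\om(J)$, and the same argument gives \eqref{theta2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Extend the solutions $\psi_\pm$ to the whole line and abbreviate $m_\pm=m_\pm(0,\cdot)$. The kernel of the resolvent of $H$ is symmetric in $x,y$ and equals
\[
R(x,y,z)=-\frac{\psi_+(x,z)\psi_-(-y,z)}{m_+(z)+m_-(z)},\qquad y\le x .
\]
It is continuous up to $I$, so Stone's formula gives
\begin{equation}\label{kernel}
[\E^{-\I t\om(H)}\chi(H)](x,y)=\frac1{2\pi\I}\int_J\E^{-\I t\om(E)}\chi(E)\big(R(x,y,E)-\ol{R(x,y,E)}\big)dE .
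\end{equation}
We claim that $R(x,y,\cdot)$ is a sum of at most two terms $a\,\E^{\I\theta\circ\om}$, in which $\|a\|_{C^\alpha(J)}\le C$ and $\theta$ satisfies \eqref{theta3} for some $L\ge0$, and also \eqref{theta2} if \eqref{limits} holds. Note that these bounds are preserved when two phases and the corresponding lengths $L$ are added.

If $y\le0\le x$, the claim follows by applying Lemma~\ref{L:factor} on both half-lines, with $L=x+|y|$. If $0\le y\le x$, we write
\[
\psi_-(-y,E)=r(E)\psi_+(y,E)+(1-r(E))\ol{\psi_+(y,E)},\qquad r=-\frac{m_-+\ol{m_+}}{2\I\im m_+}\in C^\alpha(J).
\]
The product $\psi_+(x,E)\psi_+(y,E)$ has the required form with $L=x+y$. By \eqref{modulus},
\[
\psi_+(x,E)\ol{\psi_+(y,E)}=\frac{\im m_+(0,E)}{\im m_+(y,E)}\cdot\frac{\psi_+(x,E)}{\psi_+(y,E)},
\]
and this has the required form with $L=x-y$ by Lemmas~\ref{L:holder} and \ref{L:factor}. The case $y\le x\le0$ follows by reflection.

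Now substitute $\xi=\om(E)$ in \eqref{kernel} and apply Lemma~\ref{L:vdC} with H\"older exponent $\beta$. We take $k=3$ in general and $k=2$ under \eqref{limits}. The terms coming from $\ol R$ are treated by taking complex conjugates and replacing $t$ with $-t$. This bounds \eqref{kernel} by $C(1+|t|)^{-\beta}$ uniformly in $x$ and $y$, which is \eqref{disp}.
\end{proof}

The free operator shows that the exponent $1/2$ cannot be improved. The other two exponents are optimal as well.

\begin{proposition}\label{sharp}
i) For every nonconstant periodic $V$ there are $I$ and $\chi$ such that the densities of $\rho_\pm$ are positive and analytic on $I$, and \eqref{disp} fails for all $\beta>1/3$.

ii) For every $\alpha\in(0,1)$ there is $V\in L^2(\R)$ which satisfies the assumptions of Theorem~\ref{T3} with $I=(0,\infty)$, and for which \eqref{disp} fails, for some $\chi$, for all $\beta>\alpha$.

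iii) Let $\delta(t)>0$ tend to zero as $t\to\infty$. There are $V\in L^2(\R)$, for which $\rho_\pm$ have positive continuous densities on $(0,\infty)$, a function $\chi\in C_c^\infty(0,\infty)$, and a bounded compactly supported $f$, such that
\[
\limsup_{t\to\infty}\delta(t)^{-1}\|\E^{-\I tH}\chi(H)f\|_{L^\infty}=\infty .
\]
\end{proposition}

\begin{proof}
Part i) is well known (cf.\ \cite{Kor,Cu}), and we recall the reason. Let the period be one, let $I$ be the interior of the lowest component of the spectrum, and let $k(E)$ be the quasi-momentum. Then $k'''>0$ on $I$, and $k'\to\infty$ at both ends. So $k'$ has a nondegenerate minimum at a point $E_*$. For $x\in\mathbb N$ the kernel \eqref{kernel} at $(x,0)$ equals
\[
\frac1{2\pi}\int_I\E^{-\I tE}\chi(E)\frac{\cos(xk(E))}{\im m_+(0,E)}\,dE .
\]
If $\chi(E_*)\ne0$ and $t=xk'(E_*)$, stationary phase shows that it has the exact order $t^{-1/3}$.

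For ii) and iii) take a nonzero $\varsigma\in C_c^\infty(2,3)$ with $0\le\varsigma\le1$, positive numbers $\eps_j$ with $\sum\eps_j\le1/4$, and $t_j\ge1$ with $t_{j+1}\ge2t_j$. Let
\[
d\rho(E)=\Big(\frac{\sqrt E}\pi+\varsigma(E)\sum_j\eps_j\cos(t_jE)\Big)dE,\qquad E\ge0 .
\]
The density is continuous, positive for $E>0$, and equal to the free one outside $[2,3]$. Such a measure satisfies the four conditions of the Killip--Simon theorem \cite[Theorem~1.2]{KS}. It is therefore the Dirichlet spectral measure of a potential in $L^2(0,\infty)$. We extend this potential to an even function, so that $\rho_\pm=\rho$.

Let $f(x)=\operatorname{sgn}x$ for $|x|<\ell$ and $f(x)=0$ otherwise. Put $\hat f(E)=\int_0^\ell s(x,E)\,dx$, where $s$ is the solution with initial data $(0,1)$. This function is entire, and it is positive on $[2,3]$ if $\ell$ is small. Let $\chi=1$ on $[2,3]$. On odd functions $H$ acts as $H_+$, and hence
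\[
\langle f,\E^{-\I t_jH}\chi(H)f\rangle=2\int\E^{-\I t_jE}\chi\hat f^2d\rho=\eps_j\int\varsigma\hat f^2dE+\mathcal O(t_j^{-2}).
\]
For ii) take $t_j=2^j$ and $\eps_j=c\,2^{-j\alpha}$, which gives a density of class $C^\alpha$. For iii) take $\eps_j=c\,2^{-j}$ and let $t_j$ grow sufficiently fast.
\end{proof}

\section{The Klein--Gordon equation}\label{KG-sec}

\begin{proof}[Proof of Theorem~\ref{T4}]
Part i) is the second case of \eqref{omega}, for which the proofs of Theorems~\ref{T1}--\ref{T3} were carried out above. On $\Hac$ the operator $\om(H)$ is bounded below by a positive constant because of \eqref{gap}. A solution of \eqref{KG} with data in $\Hac$ is given by
\[
u(t)=\E^{-\I t\om(H)}f_1+\E^{\I t\om(H)}f_2,\qquad f_{1,2}=\tfrac12\big(u(0)\pm\I\,\om(H)^{-1}\dot u(0)\big).
\]
In the situation of ii) both $f_1$ and $f_2$ belong to $H^1\cap\Hac$, since $\om(H)^{-1}$ maps $\Hac$ into the form domain. So ii) follows from the version of \eqref{Lp} in part i). For iii) we apply the same formula to $\chi(H)u$ and use the version of \eqref{disp} in part i) with the two cutoff functions $\chi$ and $\chi/\om$.
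\end{proof}

\appendix
\section{An oscillatory integral with H\"older amplitude}

We prove the variant of the van der Corput lemma which was used in Section~\ref{H-sec}.

\begin{lemma}\label{L:vdC}
Let $J$ be a compact interval, $k\in\{2,3\}$ and $0<\beta\le1/k$. Let $\theta$ be smooth and real on $J$, and suppose that for some $L\ge0$
\[
|\theta'|+|\theta''|\le C_0(1+L),\qquad|\theta^{(k)}|\ge c_0L-C_0 .
\]
Then
\[
\Big|\int_J\E^{\I(\theta(\xi)-t\xi)}a(\xi)\,d\xi\Big|\le C(1+|t|)^{-\beta}\|a\|_{C^\beta(J)},\qquad t\in\R,
\]
where $C$ depends only on $J$, $\beta$ and $c_0,C_0>0$.
\end{lemma}

\begin{proof}
We may assume that $\|a\|_{C^\beta}=1$ and that $|t|$ is large. Put $\phi(\xi)=\theta(\xi)-t\xi$. For $R\ge1$, mollification at scale $1/R$ splits $a=a_1+a_2$ with $|a_1|\le1$, $|a_1'|\le CR^{1-\beta}$ and $|a_2|\le CR^{-\beta}$. Suppose that $J'\subset J$ is an interval on which $|\phi'|\ge R$ and the total variation of $1/\phi'$ is at most $C/R$. Integrating by parts in the term with $a_1$, we get
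\begin{equation}\label{piece}
\Big|\int_{J'}\E^{\I\phi}a\,d\xi\Big|\le C\big(R^{-1}+|J'|R^{-\beta}\big).
\end{equation}
If $|t|\ge2C_0(1+L)$, this applies with $J'=J$ and $R=|t|/2$, and the lemma follows.

Otherwise $L\ge c|t|$ is large, $|\phi'|\le CL$ and $|\phi^{(k)}|\ge c_0L/2$. Then the set $\{|\phi'|\le R\}$ has measure at most $C(R/L)^{1/(k-1)}$. The set $\{R<|\phi'|\le2R\}$ is a union of at most four intervals on which $\phi'$ is monotone. We estimate the integral over $\{|\phi'|\le L^{1/k}\}$ by the measure of this set, and we use \eqref{piece} for $R=2^jL^{1/k}\le CL$, $j\ge0$. The total is at most
\[
CL^{-1/k}+C\sum_R\Big(R^{-1}+(R/L)^{1/(k-1)}R^{-\beta}\Big)\le C\big(L^{-1/k}+L^{-\beta}\big),
\]
where we used $\beta<1/(k-1)$. Since $\beta\le1/k$ and $L\ge c|t|$, this is $\mathcal O(|t|^{-\beta})$.
\end{proof}

\end{document}
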